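\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\Gd}{G^{(d+1)}}

\begin{document}
\title{Sharp thresholds for spanning spheres in hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{spanning sphere} in a $(d+1)$-uniform hypergraph is a set of edges that triangulates the $d$-dimensional sphere and covers every vertex; for $d=1$, this is a Hamiltonian cycle. We prove that for $d=3$, for $d=4$ and for all sufficiently large $d$, the random $(d+1)$-uniform hypergraph on $n$ vertices acquires a spanning sphere at the sharp threshold $(\eu/(\gamma_d n))^{1/d}$, where $\gamma_d=(d+1)^{d+1}/d^d$. This carries a theorem of Luria and Tessler beyond dimension two. The proof bypasses Gromov's problem on the number of triangulated spheres, and it also shows that there are at most $2^{O(m)}m^{m/10}$ triangulated $3$-manifolds with $m$ tetrahedra.
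\end{abstract}
\maketitle

\section{Introduction}
Much of the theory of random graphs has grown out of the question of when a prescribed spanning structure first appears. For Hamiltonian cycles in graphs, the answer goes back to P\'osa~\cite{Posa} and to Koml\'os and Szemer\'edi~\cite{KS}. It is now also known for hypergraphs, if by a cycle one means a cyclic chain of overlapping edges. Building on work of Dudek and Frieze~\cite{DF}, Narayanan and Schacht~\cite{NS} proved that the first moment gives the sharp threshold whenever consecutive edges share at least two vertices, and Chin~\cite{Chin} determined the critical window. When consecutive edges share one vertex, the sharp threshold is due to Frieze and P\'erez-Gim\'enez~\cite{FP}, and Le\'on and Liu~\cite{LL} found the hitting time in $3$-graphs. Zhukovskii~\cite{Zhu} showed that the first moment is also sharp for many regular spanning subgraphs.

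Such cycles are one-dimensional objects, whatever the size of their edges. A Hamiltonian cycle in a graph is a triangulated circle through all the vertices, and its topological counterpart in a $(d+1)$-uniform hypergraph (or \emph{$(d+1)$-graph}) is a triangulated $d$-sphere through all the vertices. Dirac-type problems for this notion are studied in~\cite{GHMN,ILMPS}. In the random setting, Luria and Tessler~\cite{LT} proved that the sharp threshold for $d=2$ is $(27\eu/(256n))^{1/2}$; see~\cite{VZ} for planar triangulations in random graphs. For $d\ge3$, as far as we know, not even the order of magnitude of the threshold had been found. We determine the sharp threshold in dimensions three and four, and in all but finitely many others.

A \emph{spanning sphere} in a $(d+1)$-graph is a set of edges that covers every vertex and generates a simplicial complex homeomorphic to $S^d$. We put
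\[
\gamma_d=\frac{(d+1)^{d+1}}{d^d}\qquad\text{and}\qquad p^*_d(n)=\Big(\frac{\eu}{\gamma_d\, n}\Big)^{1/d},
\]
and we let $\Gd(n,p)$ denote the binomial random $(d+1)$-graph on $n$ vertices.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ such that if $d\in\{3,4\}$ or $d\ge d_0$, then for every $\eps>0$, as $n\to\infty$,
\[
\Prob\big(\Gd(n,p)\text{ contains a spanning sphere}\big)\to
\begin{cases}
1&\text{if }p>(1+\eps)p^*_d(n),\\
0&\text{if }p<(1-\eps)p^*_d(n).
\end{cases}
\]
\end{theorem}

We prove the $1$-statement for every $d\ge3$. We do not prove the $0$-statement for $5\le d<d_0$, and we make no attempt to optimise $d_0$.

The density $p^*_d$ is where the expected number of spanning \emph{stacked} spheres, the simplest triangulations of $S^d$, begins to grow. The sphere we find above the threshold is stacked, while below it we exclude even homology spheres. In the dimensions covered, the threshold is therefore the same for stacked, polytopal, shellable and arbitrary spheres. This differs from $d=2$, where the constant of Luria and Tessler comes from counting all triangulations.

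The hard half of Theorem~\ref{main} is the $0$-statement, which in~\cite{NS} and~\cite{LT} is a short calculation. For $d\ge3$, a $d$-sphere on $n$ vertices may have far more than linearly many facets, and nobody knows how many such spheres there are. Whether the number of $d$-spheres with $m$ facets is at most exponential in $m$ is a well-known problem of Gromov~\cite{Gromov}, which to our knowledge is open. Exponential bounds are known for special classes~\cite{DJ,BZ,Ben}, and superexponential bounds for coloured triangulations appear in~\cite{Riv,CP}. We prove that the facets a sphere has beyond the minimum cost more in probability than they contribute in entropy. In dimension three, our estimate holds for all manifolds.

\begin{theorem}\label{count}
Up to isomorphism, there are at most $2^{O(m)}m^{m/10}$ simplicial complexes with $m$ tetrahedra that triangulate a connected closed $3$-manifold.
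\end{theorem}

To prove the $0$-statement, we cut a sphere into simplices and irreducible pieces. The simplices account for the constant $\gamma_d$, and we show that the irreducible pieces have short descriptions, read off from a random ordering of their vertices. Several ingredients are borrowed. Describing a triangulation by a tree of simplices and local identifications is due to Durhuus and Jonsson~\cite{DJ} and to Benedetti and Ziegler~\cite{BZ}, and the planarity of links is exploited in~\cite{Ben,CP}. Averages over vertex orderings appear in work of Bagchi and Datta~\cite{BD} and Murai~\cite{Murai} on face numbers, and random orderings are a standard way to find contagious sets~\cite{ABW}. Our second moment calculation follows the outline of~\cite{DF,NS}.

Section~\ref{prelim} contains the facts about triangulations that we need. Both theorems are proved in Section~\ref{proof}, and Section~\ref{conc} lists two open problems.

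\section{Preliminaries}\label{prelim}
We identify a pure $d$-dimensional complex $X$ with its set of facets, and write $v(X)$ and $m(X)$ for its numbers of vertices and facets. A \emph{ridge} is a face with $d$ vertices, and $\partial S$ is the boundary of the simplex on $S$. We abbreviate $(F\setminus\{u\})\cup\{a\}$ to $F-u+a$.

From now on, a \emph{manifold} is a connected pure $d$-dimensional complex in which the link of every nonempty face $\sigma$ has the mod $2$ homology of $S^{d-|\sigma|}$. A \emph{sphere} is a manifold with the mod $2$ homology of $S^d$. Every triangulation of $S^d$ is a sphere in this sense.

We use the following standard properties of manifolds. Links of dimension at most two are homeomorphic to spheres. The \emph{dual graph} $\Gamma$, in which two facets are adjacent if they share a ridge, is $(d+1)$-regular and connected. For every face $\sigma$, the subgraph $\Gamma_\sigma$ induced by the facets containing $\sigma$ is connected too. In particular, no nonempty proper set of facets is a mod $2$ cycle. A \emph{rooted} manifold has a distinguished facet whose vertices are ordered. It has no nontrivial automorphisms, and we always count rooted manifolds up to isomorphism.

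For a facet $F$ and $u\in F$, the \emph{neighbour of $F$ across $u$} is the other facet $F_u=F-u+a(u)$ containing $F-u$. The fibres of the map $u\mapsto a(u)$ are the \emph{classes} of $F$. If $A$ is a class with image $a$, then the link of $F\setminus A$ contains $\partial(A+a)$, and so equals it. A sphere is \emph{irreducible} if all classes of all its facets have size at most $d-2$.

The \emph{excess} of $X$ is
\[
\xi(X)=m(X)-d\,v(X)+(d+2)(d-1).
\]
It vanishes for the boundary of a simplex. It is additive under the \emph{connected sum}, which glues two spheres along a facet and deletes that facet. If $S+x$ and $S+y$ are adjacent facets and $xy$ is not an edge, then we may replace them by the $d$ facets $S-z+x+y$ with $z\in S$. We call this bistellar flip an \emph{expansion}; it increases the excess by $d-2$.

\begin{proposition}\label{reduce}
Let $d\ge3$. A sphere $X$ that is neither irreducible nor the boundary of a simplex is a connected sum of two spheres or an expansion of a sphere.
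\end{proposition}
\begin{proof}
Suppose first that $\partial S$ is a subcomplex of $X$ for some $(d+1)$-set $S$ that is not a facet. Then $\partial S$ is the mod $2$ boundary of two complementary sets $B_1,B_2$ of facets; put $X_i=B_i\cup\{S\}$. As every $\Gamma_\sigma$ is connected, $X_1$ and $X_2$ meet only in the simplex on $S$. By the Mayer--Vietoris sequence, their reduced homology groups together have rank two and lie in degree $d$. Each $X_i$ is a cycle, so each has the homology of $S^d$. The same argument applies in the link of any proper subset of $S$, and the other links are unchanged. Hence $X$ is the connected sum of the spheres $X_1$ and $X_2$.

Now suppose that there is no such $S$. A class of size at least $d$ would give a vertex $w$ with link $\partial S$; then $S$ would be a facet, and $X=\partial(S+w)$. So some class has size $d-1$, which gives an edge $xy$ with link $\partial S$, where $|S|=d$. If $S$ were a face, then $S+x$ would be a facet with a class of size at least $d$. Thus $S$ is not a face, and replacing the facets containing $xy$ by $S+x$ and $S+y$ gives a sphere of which $X$ is an expansion.
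\end{proof}

A \emph{stacked} sphere is a connected sum of boundaries of simplices. It has excess zero and a vertex of degree $d+1$. For $d\ge2$, its simplices are the $(d+2)$-cliques of its graph, so rooted stacked spheres made of $j$ simplices correspond to $(d+1)$-ary trees with $j$ nodes. Their number is
\begin{equation}\label{fuss}
\frac{1}{dj+1}\binom{(d+1)j}{j}=\Theta\big(j^{-3/2}\gamma_d^{\,j}\big).
\end{equation}

\begin{proposition}\label{sparse}
A nonempty proper subset of the facets of a stacked sphere that covers $u$ vertices has at most $d(u-d-1)+1$ members.
\end{proposition}
\begin{proof}
The whole sphere has $d(v-d-1)+2$ facets, so it suffices to bound the number of facets inside a proper subset $U$ of the vertices with $|U|\ge d+1$. The bound is clear for the boundary of a simplex. Otherwise, the sphere arises from a smaller one by subdividing a facet $B$ with a new vertex $w$, and we use induction. If $w\notin U$, the bound is inherited, since $B$ has been deleted. If $w\in U$, then $U$ contains exactly $d$ more facets than $U-w$ did when $B\subset U$, and at most one more when $B\not\subset U$.
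\end{proof}

We need the following theorem of Walkup~\cite{Walkup}.

\begin{proposition}\label{walkup}
Every $3$-dimensional manifold $X$ has $\xi(X)\ge0$, with equality only if $X$ is a stacked sphere.\qed
\end{proposition}

The next inequality is essentially due to Burton, Datta, Singh and Spreer~\cite{BDSS}; see also~\cite{Murai}. We include a short proof.

\begin{proposition}\label{planar}
In a triangulated $2$-sphere with $N$ vertices, select each vertex independently with probability $t$, and let $c$ be the number of components of the graph induced by the selected vertices. Then
\[
\E[c]-1\le (N-3)\,t(1-t)^3-(1-t)^3 .
\]
If no vertex has degree $3$, then the inequality is strict for some $t$.
\end{proposition}
\begin{proof}
Equality holds for $N=4$. For $N\ge5$, it is classical that some edge $xy$ can be contracted to give a triangulated $2$-sphere. Condition on the selection of the other vertices, and let $j$ be the number of their components that are adjacent to both $x$ and $y$. Considering the four possibilities for $x$ and $y$ shows that the contraction lowers the conditional expectation of $c$ by exactly $t(1-t)(1-j)$. Since $x$ and $y$ have two common neighbours, $\Prob(j=0)\le(1-t)^2$, and the inequality follows by induction.

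As $t\to1$, the two sides are $s(1-t)^3+O((1-t)^4)$ and $(N-4)(1-t)^3+O((1-t)^4)$ when $N\ge5$, where $s$ is the number of separating triangles. Cutting along these triangles gives $s+1$ pieces whose orders $N_i$ satisfy $\sum_i(N_i-3)=N-3$. So $s=N-4$ only if the sphere is stacked, in which case it has a vertex of degree $3$.
\end{proof}

Lastly, we use the inequality $\Prob(Y>0)\ge\E[Y]^2/\E[Y^2]$ for non-negative $Y$, Stirling's formula, and the bound $(n-u)!/n!\le(\eu/n)^u$ for $0\le u\le n$.

\section{Proof of the main result}\label{proof}
Throughout this section, $d\ge3$ is fixed and $\gamma=\gamma_d$. The letter $C$ denotes a constant that may depend on fixed parameters and may change from line to line. We first count irreducible spheres, and then estimate the first and second moments.

\begin{lemma}\label{low}
Let $d\in\{3,4\}$. There are at most $C^m m^{\xi/10}$ rooted spheres with $m$ facets and excess $\xi$, and for $d=3$ the same bound holds for rooted manifolds. Moreover, every irreducible sphere satisfies $m\le C\xi$.
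\end{lemma}
\begin{proof}
Let $X$ be a manifold whose vertices have been ordered. In this proof, $\sigma$ ranges over the faces with $d-2$ vertices, whose links are triangulated $2$-spheres. A vertex of the link of $\sigma$ is \emph{early} if it precedes the last vertex of $\sigma$. Let $c(\sigma)$ be the number of components that the early vertices induce in the link, and put
\[
k=1+\sum_\sigma\big(c(\sigma)-1\big).
\]

\begin{claim}\label{glue}
We always have $k\ge0$. For any $\kappa$, at most $C^m m^{\kappa}$ rooted manifolds with $m$ facets have an ordering with $k\le\kappa$.
\end{claim}
\begin{proof}
We go through the faces $\sigma$ in lexicographic order and build a set $E$ of edges of $\Gamma$. When we reach $\sigma$, call an edge of $\Gamma$ \emph{known} if it lies in $E$ or in $\Gamma_{\sigma'}$ for some earlier $\sigma'$.

A ridge that contains $\sigma$ and an early vertex contains an earlier $\sigma'$, so the corresponding edge is known. Hence the facets containing $\sigma$ and an early vertex lie in at most $c(\sigma)$ components of the known part of $\Gamma_\sigma$. The other facets of $\Gamma_\sigma$ are those whose first $d-2$ vertices form $\sigma$; suppose that there are $r(\sigma)$ of them. We add at most $c(\sigma)+r(\sigma)-1$ edges to $E$ so that the known edges contain a spanning tree $T_\sigma$ of $\Gamma_\sigma$. Since $\sum_\sigma r(\sigma)=m$, we finish with $|E|\le m-1+k$. By induction, each $\Gamma_\sigma$ lies within one component of $E$. Therefore $E$ contains a spanning tree $T$ of $\Gamma$, and $k\ge0$.

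We now describe $X$. Number the vertices within each facet, and record for each facet and each of its ridges how these numbers match those of the neighbour. Since the graphs $\Gamma_w$ of the vertices $w$ are connected, it only remains to say which facets are glued together. The rooted tree $T$ can be specified in $C^m$ ways. For each of the at most $\kappa$ other edges of $E$, we mark one of its ends and name the facet at its other end. This gives at most $C^m m^\kappa$ possibilities.

The triangles of the link of $\sigma$, glued along $T_\sigma$ only, form a triangulated polygon. Its sides are identified in pairs to give a $2$-sphere, so the pairing is non-crossing. It is therefore determined by a starting side, a direction, and an opening or closing bracket on each side. For each facet $F$ and each $\sigma\subset F$, we record which of the three ridges between $\sigma$ and $F$ belong to $T_\sigma$, together with this data for the others. That takes $O(1)$ bits per facet.

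To decode, start from $E$. Whenever all the edges of some $T_\sigma$ have been recovered, which the records allow us to recognise, read off the remaining edges of $\Gamma_\sigma$ from the brackets. The first $\sigma$ not yet treated is always available, so we recover all of $\Gamma$.
\end{proof}

Now order the vertices by independent uniform times in $[0,1]$. Given the largest time $t$ in $\sigma$, the vertices of its link are early independently with probability $t$. Let $N_\sigma$ be the order of the link, and let $f_i$ be the number of $i$-dimensional faces of $X$. We apply Proposition~\ref{planar} and integrate over $t$.

If $d=3$, then $t$ is uniform and $\E[c(\sigma)]-1\le(N_\sigma-8)/20$. Each link has $2N_\sigma-4$ triangles, so $f_1=m+v$, and
\[
\E[k]\le1+\frac{2f_1-8v}{20}=\frac{\xi}{10}.
\]
If $d=4$, then $t$ has density $2t$ and $\E[c(\sigma)]-1\le(N_\sigma-6)/30$. Counting triangles in links gives $3f_2=5m+2f_1$. For a sphere, Euler's relation and $2f_3=5m$ then give $f_1=3v+m/2-6$, so
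\[
\E[k]\le1+\frac{3f_2-6f_1}{30}=\frac{m-4v+18}{10}=\frac{\xi}{10}.
\]
In both cases some ordering has $k\le\xi/10$, and Claim~\ref{glue} gives the first assertion.

Let $X$ be an irreducible sphere. As $m\le\xi+dv$, it suffices to show that $v\le C\xi$.

Suppose that $d=3$; we may assume that $\xi\le v$. Then $f_1\le5v$, so at least half of the vertices have degree at most $20$. By irreducibility, no vertex link has a vertex of degree $3$. There are finitely many possible links of order at most $20$, so by Proposition~\ref{planar} each of these vertices improves our bound on $\E[k]$ by an absolute constant $\eta>0$. Hence $0\le\E[k]\le\xi/10-\eta v/2$.

Suppose that $d=4$. No vertex link has a vertex of degree $4$, so no vertex link is stacked. By Proposition~\ref{walkup}, each has excess at least $1$ as a $3$-sphere. These excesses sum to $5m-6f_1+10v=2\xi$, so $v\le2\xi$.
\end{proof}

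In high dimensions we describe a sphere differently. One sphere will be exceptional: the join $J$ of the boundaries of two simplices with $d-1$ and $4$ vertices, which has excess $2d-6$.

\begin{lemma}\label{high}
If $d$ is sufficiently large, then there is a $\delta=\delta(d)>0$ such that, for all $v\le n$, the number of rooted irreducible spheres other than $J$ with $v$ vertices and $m$ facets is at most
\[
C^m\,n^{(1-\delta)m/d-v+d-1}.
\]
\end{lemma}
\begin{proof}
Let $L\ge4$ be a constant. A pair $\{u,u'\}$ in a facet $F$ is \emph{short} if the link of $F-u-u'$ is a cycle of length at most $L$, and \emph{long} otherwise. A pair inside one class is short, as its cycle is a triangle.

Given weights $w(F)\in\{0,1,2\}$ on the facets, consider the following process, which runs in steps. Facets of weight $2$ are active from the start. A facet of weight $1$ becomes active once it has an active neighbour. Any facet becomes active once its neighbours across both vertices of a short pair are active.

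\begin{claim}\label{contagion}
Fix $L$ and $R$. For $v\le n$, at most $C^m n^{\lambda-v+d-1}$ rooted spheres with $v$ vertices and $m$ facets have weights of total at most $\lambda$ for which all facets become active within $R$ steps.
\end{claim}
\begin{proof}
Using a proper $(d+2)$-colouring of $\Gamma$, split the steps into a bounded number of \emph{rounds}, each an independent set of $\Gamma$. Call a facet a \emph{source} if it has no neighbour in an earlier round. Call it \emph{free} if its neighbours across some short pair both lie in earlier rounds. Suppose that there are $h_0$ sources, and $h_1$ facets that are neither sources nor free. Then $2h_0+h_1\le\lambda$.

Build a spanning tree $T$ of $\Gamma$ by going through the facets round by round and joining each to as many earlier neighbours as possible without creating a cycle. For a free facet, begin with a neighbour from its short pair. After each round, $T$ spans every component of the part of $\Gamma$ processed so far. Every facet other than a source sends at least one edge of $T$ to an earlier facet. As $T$ has $m-1$ edges, at most $h_0-1$ facets send more than one. Call a free facet \emph{determined} if it sends exactly one. There are at least $m-h_0-h_1-(h_0-1)\ge m+1-\lambda$ determined facets.

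Give each facet $d+1$ \emph{slots}, one for each of its vertices. Using $O(m)$ bits, we record $T$, the matching of slots along its edges, the rounds, the determined facets and their short pairs. We then supply enough information to ensure that, after each round, the decoder knows which slots within each component carry the same vertex.

In a given round, the decoder first makes the identifications forced by the new edges of $T$. This sorts the slots of each new component into groups. It lists these groups in a fixed order, starting with those that contain a slot from an earlier round. For each group, we record whether its vertex has already occurred in the list. If so, we call the group a \emph{repeat}, and we specify its vertex among the at most $n$ vertices listed so far.

Let $F$ be a determined facet of this round, with short pair $\{u,u'\}$ and with its edge of $T$ leading to $F_u$. The slot of $u$ forms a group by itself. It is a repeat, because $u$ lies in the earlier facet $F_{u'}$ of the same component. When the decoder reaches this group, it knows the vertices of $F-u-u'$ and all the earlier facets of the component that contain them. So there are at most $L$ candidates for $u$, and this repeat costs only $O(1)$ bits.

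In the course of the process, $(d+1)m$ slots are merged into $v$ vertices. Each edge of $T$ performs exactly $d$ mergers and each repeat performs one, so there are $m+d-v$ repeats. At most $\lambda-v+d-1$ of them cost a factor of $n$. As the number of rounds is bounded, everything else takes $O(m)$ bits.
\end{proof}

It remains to find light weights.

\begin{claim}\label{weights}
If $d$ is sufficiently large, then there are $L$, $R$ and $\delta>0$ such that every irreducible sphere $X\ne J$ has weights of total at most $(1-\delta)m/d$ for which all facets become active within $R$ steps.
\end{claim}
\begin{proof}
Suppose that a facet $F$ has long pairs $\{u,u'\}$ and $\{u,u''\}$. In the link of $F-u-u'-u''$, the triangle $uu'u''$ then has two vertices of degree greater than $L$. A triangulated $2$-sphere of order $N$ has at most $6N/L$ such vertices, at most $18N/L$ edges among them, and so at most $36N/L$ such triangles. Summing over links, we see that all but $O(m/L)$ facets are \emph{tame}, meaning that in the facet and in each of its neighbours the long pairs form a matching.

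Give the vertices independent uniform times $\tau(x)\in\{1,\dots,M\}$, and define the \emph{height} of a facet $F$ to be $\sum_{x\in F}2^{-\tau(x)}$. Let
\[
D(F)=\{u\in F:\tau(a(u))<\tau(u)\},
\]
so that $F_u$ is higher than $F$ for all $u\in D(F)$. We set $w(F)=2$ if $F$ is not tame, or if two vertices of the facets within distance two of $F$ receive the same time. These facets contribute $O(m/L+m/M)$ to the expected total weight. For the remaining facets, the times of the nearby vertices are in uniformly random order, and we set
\[
w(F)=\begin{cases}
2&\text{if }D(F)=\emptyset,\\
1&\text{if }|D(F)|=1\text{ or }D(F)\text{ is a long pair},\\
0&\text{otherwise},
\end{cases}
\]
with one exception introduced below. In the last case $D(F)$ contains a short pair, since $F$ is tame. The weights will have the property that once all facets higher than $F$ are active, $F$ becomes active within two steps. There are at most $M^{d+1}$ heights, so we may take $R=2M^{d+1}$.

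Let $W(F)$ be the expected weight of a tame facet $F$ under a uniformly random order. We shall show that $dW(F)$ is bounded above by a constant less than $1$ that does not depend on $L$ or $M$. The claim then follows by taking $L$ and $M$ large.

Let the classes of $F$ have sizes $s_1,\dots,s_r$, and put $\Pi=\prod_i(s_i+1)^{-1}$. The sets obtained by adding to each class its image under $a$ are disjoint. Hence the numbers of vertices of $D(F)$ in the classes are independent and uniform on $\{0,\dots,s_i\}$. It follows that
\[
W(F)\le(2+r+\Lambda)\,\Pi,\qquad\text{where}\qquad\Lambda=\sum_{\{u,u'\}\text{ long}}\frac1{s(u)s(u')}\le\frac12\sum_{i=1}^r\frac1{s_i},
\]
and $s(u)$ is the size of the class of $u$. The last inequality holds because the long pairs form a matching.

Among size sequences with given $r$ and a given upper bound on the sizes, $\Pi$ is largest for the most unbalanced one. Recall that all $s_i\le d-2$. With $o(1)$ referring to $d\to\infty$, we obtain the following bounds.
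\[
\begin{array}{l|c|c}
\text{class sizes}&2+r+\Lambda\text{ is at most}&1/\Pi\text{ is at least}\\\hline
(d-2,2,1)&23/4+o(1)&6(d-1)\\
(d-2,1,1,1)&15/2+o(1)&8(d-1)\\
\text{all}\le d-3,\ r=2&17/4&5(d-2)\\
\text{all}\le d-3,\ r=3&13/2&8(d-2)\\
\text{all}\le d-3,\ r=4&8&12(d-2)\\
r\ge5&3r/2+2&2^{r-1}(d+3-r)
\end{array}
\]
The ratio in the last row decreases with $r$ for $5\le r\le d+1$. So in all these cases $dW(F)\le23/24+o(1)$.

This leaves the facets $F=A\cup K$ with two classes of sizes $|A|=d-2$ and $|K|=3$; let their images be $a$ and $b$. Here $\Lambda\le1/(d-2)$, so
\begin{equation}\label{borderline}
(2+r+\Lambda)\,\Pi=1/d+O(1/d^2),
\end{equation}
and we need a small saving. For $x\in K$ and $y\in A$, write the neighbour of $F_y=F-y+a$ across $x$ as $F_y-x+b(x,y)$. We have $b(x,y)\ne y$, as otherwise $F_x=F-x+a$. Thus $b(x,y)\notin F+a$. If $b(x,y)=b$, then the link of $F-x-y$ is a $4$-cycle. If this held for all $x$ and $y$, then $X$ would contain the join of $\partial(A+a)$ and $\partial(K+b)$, and so $X=J$.

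We may therefore fix $y\in A$ and $x'\in K$ with $b(x',y)\ne b$. If $y$ forms a long pair of $F$ with a vertex of $K$, we take $x'$ to be that vertex. As $F$ is tame, there is an $x\in K-x'$ such that $\{x,x'\}$ is short in $F_y$ and $\{x,y\}$ is short in $F$. Put $z=b(x,y)$ and $z'=b(x',y)$.

Consider the event that $a$ comes last in $F\cup\{a,b,z,z'\}$, and that the following come in this order: the vertices of $\{z,z'\}\setminus\{b\}$, the vertices of $K-x$, the vertex $b$, and the vertices $x$ and $y$. It has probability at least $1/(7!\,(d+5))$. On this event $D(F)=\{x\}$. Moreover, $z$ precedes $x$ and $y$, and $z'$ precedes $x'$ and $y$, so the neighbours of $F_y$ across $x$ and $x'$ are both higher than $F$. These two activate $F_y$, and then $F_x$ and $F_y$ activate $F$.

Our exception is that on this event we set $w(F)=0$ instead of $1$. By~\eqref{borderline}, this gives $dW(F)\le1-1/7!+o(1)$.
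\end{proof}

The lemma follows from Claims~\ref{contagion} and~\ref{weights}.
\end{proof}

Let $d_0$ be such that Lemma~\ref{high} holds for all $d\ge d_0$. We can now estimate the first moment.

\begin{lemma}\label{first}
Let $d\in\{3,4\}$ or $d\ge d_0$, and let $p=(1-\eps)p^*_d(n)$ with $0<\eps<1$. The expected number of spheres on all $n$ vertices in $\Gd(n,p)$ tends to $0$.
\end{lemma}
\begin{proof}
We first check that, with $P$ ranging over the rooted irreducible spheres with at most $n$ vertices,
\begin{equation}\label{irr}
\sum_P2^{m(P)}p^{\xi(P)}=o(1).
\end{equation}
If $d\in\{3,4\}$, the formulae for $f_1$ above show that $m(P)\le n^2$. By Lemma~\ref{low}, the sum is then at most $\sum_{\xi\ge1}(Cn^{1/5}p)^{\xi}$, which is $o(1)$ because $p=O(n^{-1/4})$. If $d\ge d_0$, then $J$ contributes $o(1)$. By Lemma~\ref{high}, the other spheres with $v$ vertices and $m$ facets contribute at most
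\[
C^m\,n^{(1-\delta)m/d-v+d-1}\cdot n^{-m/d+v-(d+2)(d-1)/d}\le\big(Cn^{-\delta/d}\big)^m .
\]
Summing over $m$ and $v\le(d+1)m$ gives~\eqref{irr}.

Call irreducible spheres and boundaries of simplices \emph{cells}. By Proposition~\ref{reduce} and induction on the number of facets, every sphere $X$ is built from cells by a sequence of connected sums and expansions; fix one such sequence. We regard an expansion as gluing a new cell $\partial(S+x+y)$ to the current sphere along two facets, first $S+x$ and then $S+y$. The facets of $X$ are then the facets of cells that are never glued, and the gluings determine which vertices are equal.

The \emph{blueprint} of $X$ records the cells and all the gluings, except for the second gluing of each expansion. The recorded gluings form a tree on the cells. For an omitted gluing, we only \emph{mark} the two facets involved, distinguishing the ridge $S$ in each. We do not record which marked facets belong together.

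\begin{claim}\label{blueprint}
The blueprint determines $X$ up to isomorphism.
\end{claim}
\begin{proof}
Given a facet of a cell and one of its ridges, we may \emph{walk around} the ridge. We pass to the other facet of the cell that contains the ridge, then to the facet glued to that one, carrying the ridge along, and so on. By induction on the operations, a walk that starts at a facet of the current sphere ends at the other facet of that sphere containing the same ridge.

It follows that the two marked facets of an expansion are joined by a walk around their distinguished ridges that uses only earlier gluings. The omitted gluing closes this walk into a cycle, of which it is the latest gluing. Different expansions therefore give different cycles. In particular, the walk of one expansion never meets a marked facet of another along its distinguished ridge.

We now repeat the following step. If the gluings known so far give a walk between two marked facets along their distinguished ridges, glue these facets, matching their vertices as the walk prescribes. Each gluing made in this way is correct, and the earliest missing gluing can always be made.
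\end{proof}

Put $x=(1-\eps)/\gamma$ and $z=(p^{d-2}/x)^{1/2}$, so that $z=o(1)$. Give each cell $P$ the weight $x^{v(P)-d-1}p^{\xi(P)}$ and each marked facet the weight $z$. If $X$ is built with $t$ expansions, then
\[
v(X)-d-1=\sum_P\big(v(P)-d-1\big)-t\qquad\text{and}\qquad\xi(X)=\sum_P\xi(P)+(d-2)t .
\]
So the product of the weights in its blueprint is $x^{v(X)-d-1}p^{\xi(X)}$.

The blueprint of a rooted sphere has a recursive form. It consists of a rooted cell, each of whose other facets is left alone, is marked in one of $d+1$ ways, or is glued to the root of another structure of the same form. Let $Z_h$ be the total weight of such structures of depth at most $h$ whose cells have at most $n$ vertices, with $Z_0=0$. Writing $Y_h=1+(d+1)z+Z_h$, we have
\[
Z_{h+1}\le xY_h^{d+1}+\sum_Pp^{\xi(P)}Y_h^{m(P)-1},
\]
where $P$ is as in~\eqref{irr}. If $Y_h\le1+1/d$, then $Z_{h+1}\le x\gamma/d+o(1)=(1-\eps)/d+o(1)$, uniformly in $h$. For large $n$, induction thus gives $Y_h\le1+1/d$ for all $h$.

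By Claim~\ref{blueprint}, the sum of $x^{n-d-1}p^{\xi(X)}$ over all rooted spheres $X$ with $n$ vertices is therefore at most $1$. Each can be labelled in at most $n!$ ways, so the expectation in question is at most
\[
n!\,p^{dn-(d+2)(d-1)}x^{-n}=n^{O(1)}\Big(\frac{np^d}{\eu x}\Big)^n=n^{O(1)}(1-\eps)^{(d-1)n}=o(1).\qedhere
\]
\end{proof}

We turn to the second moment, which we apply to a convenient family of stacked spheres.

\begin{lemma}\label{second}
Let $d\ge3$, and let $p=(1+\eps)p^*_d(n)$ with $\eps>0$. With probability $1-o(1)$, the hypergraph $\Gd(n,p)$ contains a stacked sphere on all $n$ vertices.
\end{lemma}
\begin{proof}
By monotonicity, we may assume that $\eps$ is small, so that
\[
\theta=\eu/(np^d)=\gamma/(1+\eps)^d>1.
\]

A \emph{block of length $\ell$} is a stacked sphere on $\{1,\dots,\ell+d+1\}$ from which two disjoint facets have been deleted: the \emph{entrance}, consisting of the first $d+1$ vertices, and the \emph{exit}, consisting of the last $d+1$. A block has $d\ell$ facets, and its graph is connected.

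We obtain a block from a rooted stacked sphere with $\ell$ vertices by taking the root as the entrance and subdividing $d+1$ more times, so that the new vertices form a facet, which we take as the exit. The original sphere can be recovered from the block. By~\eqref{fuss}, there is therefore a family $\mathcal B$ of at least $\gamma^\ell/\ell^{O(1)}$ blocks of length $\ell$, no two of which are isomorphic by a map fixing the entrance and exit pointwise. We shall take $\ell$ to be a large constant; exponents written $O(1)$ depend only on $d$.

Cover the \emph{positions} $1,\dots,n$ by consecutive intervals $V_1,\dots,V_k$, each sharing $d+1$ positions with the next. The first $k-1$ intervals have size $\ell+d+1$, and the last has size between $\ell+d+1$ and $2\ell+d$. Place any members of $\mathcal B$ on $V_1,\dots,V_{k-1}$ and one fixed block on $V_k$. Add the entrance of the first block and the exit of the last as facets, which we call \emph{caps} and regard as parts of those two blocks. The result is a stacked sphere. Finally, label the positions by a permutation of the vertices.

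Let $Y$ be the number of choices of blocks and labels whose sphere lies in $\Gd(n,p)$. Then
\[
\E[Y^2]/\E[Y]^2=\E\big[p^{-|S\cap S'|}\big],
\]
where $S$ and $S'$ arise from independent uniformly random choices. It suffices to show that, for every fixed $S$, the expectation over $S'$ is at most $1+o(1)$.

View $S\cap S'$ as a hypergraph on the positions of $S'$. Each of its connected components uses the facets of an interval of blocks. Call a block \emph{full} for the component if it is neither the first nor the last of the $k$ blocks and all its facets belong to the component. Call the other blocks of the interval \emph{partial}. The \emph{pattern} of the component records the interval, which blocks are full, and the facets used in each partial block. It does not record which members of $\mathcal B$ occupy the full blocks.

Consider a pattern with $f$ full blocks, $g$ partial blocks, $u$ positions and $h$ facets. We have $u\le d+1+\ell f+2\ell g$.

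\begin{claim}\label{deficit}
We have $du-h\ge2d+1+g/20$.
\end{claim}
\begin{proof}
Discard the caps. Suppose that what remains of the component has $h_i\ge1$ facets in the $i$-th block, covering $u_i$ positions, of which $q_i\le2d+2$ lie in the entrance or the exit. Only these positions can be shared between blocks, and each by at most two, so
\[
du-h\ge-2+\sum_i\big(du_i-h_i-dq_i/2\big).
\]
If $q_i=2d+2$, apply Proposition~\ref{sparse} to these $h_i$ facets together with the entrance and exit. The $i$-th term is then $0$ if the whole block is used, and at least $1$ otherwise. If $q_i\le2d+1$, apply it to the $h_i$ facets alone. The term is then at least $d(d+1)-1-d(2d+1)/2=d/2-1\ge1/2$. Hence $du-h\ge(g-2)/2-2$.

Proposition~\ref{sparse}, applied to $S'$, also gives $du-h\ge d(d+1)-2$. Taking one tenth of the first bound and nine tenths of the second proves the claim.
\end{proof}

Next, we count the ways to choose the full blocks and to label the $u$ positions so that the component lies in $S$. We expose its full blocks and its other facets one at a time, so that each meets a position that has already been labelled. There are $n$ choices for the first label. As $S$ has bounded degree, the facets in partial blocks contribute at most $C^g$ choices, where $C$ depends on $\ell$.

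Now consider a full block with one known label. All its labels lie within distance $\ell+d$ of that one in $S$, and hence in a set of $O(\ell^2)$ vertices. So there are $\ell^{O(1)}$ choices for the labels of its entrance and exit. These determine the mod $2$ boundary of its image, which leaves at most two choices for the image. The image and these labels determine the member of $\mathcal B$ and all its other labels, by the choice of $\mathcal B$ and the rigidity of rooted spheres. Altogether, there are at most $nC^g\ell^{O(f)}$ choices.

Different components use disjoint sets of positions and different full blocks, and $(n-U)!/n!\le(\eu/n)^U$ for the total number $U$ of positions. So the probability that the components of $S\cap S'$ have prescribed patterns, multiplied by $p^{-|S\cap S'|}$, is at most the product over these patterns of
\[
nC^g\Big(\frac{\ell^{O(1)}}{|\mathcal B|}\Big)^f\Big(\frac{\eu}{n}\Big)^up^{-h}
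=nC^g\Big(\frac{\ell^{O(1)}}{|\mathcal B|}\Big)^f\theta^up^{du-h}
\le Cnp^{2d+1}\,4^{-f}\big(Cp^{1/20}\big)^g .
\]
Here we used Claim~\ref{deficit}, and we chose $\ell$ so large that
\[
\ell^{O(1)}\theta^\ell/|\mathcal B|\le\ell^{O(1)}(1+\eps)^{-d\ell}\le1/4.
\]

A pattern has at most $n$ possible first blocks, and there are boundedly many possibilities for each partial block. The sum of the bound above over all patterns is therefore at most
\[
Cn^2p^{2d+1}\sum_{j\ge1}\big(1/4+Cp^{1/20}\big)^j=O(p)=o(1).
\]
Summing over all sets of patterns, we obtain $\E[p^{-|S\cap S'|}]\le\exp(o(1))$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Containing a spanning sphere is a monotone property. The $0$-statement follows from Lemma~\ref{first} and Markov's inequality. The $1$-statement follows from Lemma~\ref{second}, as stacked spheres are homeomorphic to $S^d$.
\end{proof}

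\begin{proof}[Proof of Theorem~\ref{count}]
A $3$-manifold has at least five vertices, so $\xi=m-3v+10\le m$. Now sum the bound of Lemma~\ref{low} over $\xi$.
\end{proof}

\section{Conclusion}\label{conc}
We close with two problems. The first is to deal with the dimensions that our argument misses.

\begin{conjecture}
The conclusion of Theorem~\ref{main} holds for every $d\ge3$.
\end{conjecture}

The dimension matters only in the proof of~\eqref{irr}, so that estimate is all that is missing for $5\le d<d_0$. It would follow from Claim~\ref{weights} in these dimensions, even with finitely many more exceptions of positive excess. Our random ordering is least efficient on facets with very few classes, and these seem to need a separate argument.

The second problem is whether the topology of the sphere plays any role. By Lemma~\ref{low} and Proposition~\ref{walkup}, the expected number of spanning $3$-manifolds of any topological type in $G^{(4)}(n,p)$ is at most
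\[
n!\sum_{\xi\ge0}(Cp)^{3n-10+\xi}\,n^{\xi/5},
\]
which tends to $0$ when $p=cn^{-1/3}$ for a small constant $c>0$. So spanning $3$-manifolds first appear at the same order of magnitude as spanning spheres. We expect the constants to agree as well.

\begin{conjecture}
For every $d\ge3$, the function $p^*_d(n)$ is the sharp threshold for $\Gd(n,p)$ to contain a spanning triangulation of some connected closed $d$-manifold.
\end{conjecture}

The obstacle is that cutting a manifold along the boundary of a simplex need not disconnect it, so its cells need not be arranged as in Claim~\ref{blueprint}.

\end{document}
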